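# The lifetime of vortices in planar Couette flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional Navier–Stokes equations around Couette flow, for vorticity perturbations of arbitrary size and sign. Let $R$ be their $L^1$ norm divided by the viscosity. We prove that every solution decays at the linear rate after time $CR\log R$ and converges to a multiple of the linear fundamental solution. This time scale is optimal. A vortex rotating with the shear survives until time $\frac{R}{4\pi}\log R+O(R)$. It keeps a fixed width, lengthens exponentially, and has a universal Cauchy–Gauss profile for almost all of its life. It then relaxes to the fundamental solution, delayed by its lifetime.

## 1. Introduction

The vorticity of a perturbation of the Couette flow $(y,0)$ on $\mathbb R^2$ solves
$$\partial_t\omega+y\partial_x\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=(-\partial_y,\partial_x)\Delta^{-1}\omega. \tag{1.1}$$
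Rescaling $z=(x,y)$ by $\sqrt\nu$, we set $\nu=1$. This divides $\|\omega\|_1$ by $\nu$. The linearized equation has the fundamental solution and semigroup
$$G(t,z)=\frac{\exp\big(-\frac{y^2}{4t}-\frac{(x-ty/2)^2}{4t(1+t^2/12)}\big)}{4\pi t\sqrt{1+t^2/12}},\qquad S(t)h(z)=\int G(t,x-\bar x-t\bar y,\,y-\bar y)\,h(\bar z)\,d\bar z .$$

A *solution* is a function $\omega\in C((0,\infty);L^1)\cap L^\infty_{\rm loc}((0,\infty);L^\infty)$ that satisfies Duhamel's formula between any two positive times and has
$$0<R:=\sup_{t>0}\|\omega(t)\|_1<\infty .$$
Thus $R$ is the circulation Reynolds number. Every nonzero $L^1$ datum generates a solution [LZZ], and solutions starting from finite measures are also allowed. The circulation $\Gamma=\int\omega$ is conserved.

### Previous results

Without the shear, Gallay and Wayne [GW] proved that every $L^1$ solution converges to an Oseen vortex. With the shear, small perturbations on $\mathbb R^2$ are treated in [AB, LLZ].

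The best large-data result we know is due to Liu, Zhang and Zhao [LZZ]. For $L^1$ data they obtain the heat-equation bound $\|\omega(t)\|_\infty\le CR/t$. For data in polynomially weighted $L^2$ spaces they prove convergence to $\Gamma G$ in weighted norms. Their estimate becomes effective after a time of about $\mathcal R^{62}$, where $\mathcal R$ is a weighted Reynolds number. A half-plane analogue, again with weights and a high power of the Reynolds number, is proved in [LMZ].

The following problems are posed in [LZZ]:

- the long-time behaviour of general $L^1$ solutions;
- sharper bounds and time scales;
- the transient nonlinear dynamics, in particular for a point vortex.

For a point vortex, they expect the method of Donati and Gallay [DG] to reach times slightly below $R$, and they ask whether linear asymptotics can be proved on that time scale.

### Results

**Theorem A (all solutions).** There are absolute constants $c,C,C_0>0$ such that every solution has the following properties, with $T_0=C_0(1+R)\log(2+R)$.

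(a) For all $t>0$,
$$\|\omega(t)\|_\infty\le CR\Big(\frac1{t^2}+\frac{e^{-ct/R}}{t}\Big).$$
In particular, $\|\omega(t)\|_\infty\le 2CR\,t^{-2}$ for $t\ge T_0$.

(b) For $s\ge T_0$ and $t\ge2s$,
$$\frac1R\|\omega(t)-S(t-s)\omega(s)\|_1\le C\,\frac{R\log s}{\sqrt{st}} .$$

(c) For $1\le p\le\infty$, we have $t^{2-2/p}\|\omega(t)-\Gamma G(t)\|_p\to0$ as $t\to\infty$. The rate is $O(t^{-1/2})$ if $\int|z||\omega|$ is finite at some positive time.

The background vorticity is $-1$, so negative vorticity rotates with the shear. Put
$$\theta=\frac R{4\pi},\qquad t_*=\theta\log\theta,$$
and assume $\theta\ge e$. We call a solution a *co-rotating vortex with constant $D$* if $\omega\le0$, $\int y\,\omega=0$, and for some $t_0\in[0,1]$ and $0<r_0\le\sqrt\theta$,
$$\int|z|^2|\omega(t_0)|\le DRr_0^2,\qquad \|\omega(t_0)\|_2^2\le DR^2r_0^{-2}. \tag{1.2}$$
Here $t_0=0$ refers to an $L^1$ initial datum. The definition covers all data $-Rr_0^{-2}\varphi(z/r_0)$, where $\varphi\in L^2$ is a fixed centred probability density with finite variance.

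It also covers every *point vortex*, meaning a solution $\omega\le0$ with $\int|z|^2|\omega(t)|\to0$ as $t\to0$. Indeed, $\frac d{dt}\int|z|^2|\omega|=2\int xy|\omega|+4R$, so $\int|z|^2|\omega(t)|\le4R(e^t-1)$. Together with (2.2) below, this gives (1.2) with $t_0=r_0=1$ and $D=7$. Point vortices exist: mollify $-R\delta_0$ and pass to the limit, using the same bounds and interior parabolic estimates.

Define the Cauchy–Gauss probability densities
$$\Psi_{a,L}(z)=\frac{L}{\pi\,(L^2+(x-a)^2)}\cdot\frac{e^{-y^2/(2\theta)}}{\sqrt{2\pi\theta}} .$$

**Theorem B (life of a vortex).** Let $\omega$ be a co-rotating vortex. The following statements hold with constants depending only on $D$, and on $\beta$ where indicated.

(a) For $\theta\le t\le t_*$,
$$\|\omega(t)\|_\infty\asymp e^{-t/\theta},\qquad \frac1R\int y^2|\omega(t)|\le C\theta .$$

(b) Let $\beta>0$. For every $t\in[\theta,t_*]$ outside a set of measure at most $C_\beta\theta$, there are $a\in\mathbb R$ and $L\asymp\sqrt\theta\,e^{t/\theta}$ such that
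$$\|\omega(t)+R\,\Psi_{a,L}\|_1\le\beta R .$$

(c) For $t>t_*$,
$$\|\omega(t)\|_\infty\asymp\frac{R}{(\theta+t-t_*)^2},\qquad \frac1R\|\omega(t)+R\,G(t-t_*)\|_1\le\frac{C\sqrt\theta\;t}{(t-t_*)^{3/2}} .$$

The exceptional times in (b) form a fraction $O(1/\log R)$ of the lifetime. The error in (c) tends to zero as $R\to\infty$, uniformly for $t\ge(1+\beta)t_*$.

Theorem B shows that Theorem A is sharp in three ways.

- We have $t_*^2\|\omega(t_*)\|_\infty/R\asymp\log^2R$, so the order of $T_0$ cannot be lowered.
- The exponential term in A(a) is optimal up to the value of $c$.
- For $0<s\le t_*/2$, the $y$-marginal of $S(t_*-s)|\omega(s)|$ is at most $CRt_*^{-1/2}$. By B(a), $\|\omega(t_*)-S(t_*-s)\omega(s)\|_1=(2-o(1))R$ as $R\to\infty$.

In particular, a co-rotating point vortex does not reach the linear regime on the time scale $R$. We do not determine the best constant $C_0$ or the exact lifetime of counter-rotating vortices. We neither use nor prove uniqueness for measure data.

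### Method

We read (1.1) as a kinetic equation with velocity variable $y$. For Theorem A we combine velocity averaging [GLPS, BD] with Fourier splitting [Sch]. The averaging estimate closes on the Biot–Savart law without any smallness assumption. It shows that $\|\omega\|_2$ halves in every period of length $CR$, until it is small.

The heuristic behind Theorem B is as follows. Long elliptical vortices in shear are classical inviscid equilibria [Ki]. A long co-rotating vortex behaves like a one-dimensional gas with logarithmic attraction, and the virial identity fixes its $y$-variance at $\theta$. Viscosity supplies energy at a constant rate, which must then go into the logarithm of the length.

The proof uses energy minus entropy, corrected by a localized virial. As in the theory of the Keller–Segel equation, coercivity comes from the logarithmic Hardy–Littlewood–Sobolev inequality.

Solutions are smooth for $t>0$, since the equation is locally uniformly parabolic in the coordinates $(x-ty,y)$. Finite moments propagate, and the integral identities below are justified by the usual cutoffs. Constants are absolute in Sections 2–3 and may depend on $D$ afterwards.

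## 2. Passive scalars

Let $u$ be smooth, bounded and divergence free, and let $P(t,s)$ be the propagator of
$$\partial_th+y\partial_xh+\nabla\cdot(uh)=\Delta h. \tag{2.1}$$
It preserves positivity and mass and contracts every $L^p$. Also $\frac d{dt}\|h\|_2^2=-2\|\nabla h\|_2^2$. After the reflection $(t,x)\mapsto(-t,-x)$, the adjoint equation has the same form, and all the norms of $u$ used below are unchanged.

We need the estimate of Carlen and Loss [CL2] with its sharp constant:
$$\|P(s+T,s)\|_{1\to2}^2\le\frac1{8\pi T},\qquad\|P(s+T,s)\|_{1\to\infty}\le\frac1{4\pi T}. \tag{2.2}$$
We recall the proof, to show that the shear is harmless. Let $h\ge0$, $1/p(t)=1-(t-s)/(2T)$, and $g^2=h^p/\|h\|_p^p$. Then
$$\frac d{dt}\log\|h\|_p=\frac{\dot p}{p^2}\int g^2\log g^2-\frac{4(p-1)}{p^2}\|\nabla g\|_2^2 .$$
Apply the logarithmic Sobolev inequality $\int g^2\log g^2\le a\|\nabla g\|_2^2-\log(\pi e^2a)$ with $a=4(p-1)/\dot p$. The total increment of $\log\|h\|_p$ is at most
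$$-\int_{1/2}^1\log\big(8\pi e^2Tq(1-q)\big)\,dq=-\tfrac12\log(8\pi T).$$
This is the first bound, and the second follows by duality.

For a time interval $I$, write $|\!|\!|\cdot|\!|\!|$ for the norm of $L^2(I\times\mathbb R^2)$, and set
$$U(I)=\|u_2\|_{L^2(I;L^\infty_yL^2_x)}.$$
Let $\hat h(t,k,\eta)$ be the unitary Fourier transform in $z$. Given $\lambda,\kappa>0$, let $\Pi$ be the Fourier projection onto $\{|k|\le\kappa,\ |\eta|\le1/\lambda\}$, and put
$$Z=\Big(\int_{|k|>\kappa}\ \sup_{|\eta|\le1/\lambda}\|\hat h(\cdot,k,\eta)\|_{L^2(I)}^2\,dk\Big)^{1/2}.$$
By Plancherel,
$$|\!|\!|(1-\Pi)h|\!|\!|\le\lambda|\!|\!|\partial_yh|\!|\!|+2\lambda^{-1/2}Z,\qquad\|\Pi h\|_2\le(\kappa/\lambda)^{1/2}\|h\|_1 . \tag{2.3}$$

**Lemma 2.1 (averaging).** Let $h\in C(I;L^1\cap L^2)$ solve (2.1), or the same equation with $\Delta$ replaced by $\nu_1\partial_x^2+\nu_2\partial_y^2$, where $\nu_1,\nu_2\ge0$. With $H=\sup_I\|h\|_2$,
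$$Z\lesssim\lambda^{3/2}|\!|\!|\partial_yh|\!|\!|+H\Big(\kappa^{-1/2}+\lambda^{-1/2}|I|^{1/2}\|u_1\|_\infty+\kappa^{-1/2}\lambda^{-3/2}U(I)\Big).$$

*Proof.* Let $I$ start at $0$. Choose a cutoff $0\le\zeta(\eta)\le1$ that equals $1$ for $|\eta|\le1/\lambda$, vanishes for $|\eta|\ge2/\lambda$, and satisfies $|\zeta'|\le\lambda$. Then $q=\zeta\hat h$ solves
$$(\partial_t-k\partial_\eta+\nu_1k^2+\nu_2\eta^2)q=\Sigma,$$
where $\Sigma$ is supported in $|\eta|\le2/\lambda$ and
$$|\Sigma|\le|k|\lambda^2|\eta\hat h|+|k||\widehat{u_1h}|+2\lambda^{-1}|\widehat{u_2h}| .$$
Integrating along characteristics and discarding the damping gives
$$|q(t,k,\eta)|\le|q(0,k,\eta+kt)|+\int_0^t|\Sigma(t-s,k,\eta+ks)|\,ds .$$
By Minkowski and Cauchy–Schwarz, uniformly in $\eta$,
$$\|q(\cdot,k,\eta)\|_{L^2(I)}\le|k|^{-1/2}\|\hat h(0,k,\cdot)\|_{L^2_\eta}+2|k|^{-1}\lambda^{-1/2}\|\Sigma(\cdot,k,\cdot)\|_{L^2_{t,\eta}} .$$
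Now take the $L^2$ norm over $|k|>\kappa$. For the last term of $\Sigma$, use $\int_{|k|>\kappa}k^{-2}dk=2/\kappa$ and
$$\sup_k\|\widehat{u_2h}(t,k,\cdot)\|_{L^2_\eta}\le\|u_2h\|_{L^2_yL^1_x}\le\|u_2\|_{L^\infty_yL^2_x}H .$$
For the other terms, use Plancherel. ∎

**Lemma 2.2 (one step).** There is an absolute constant $K\ge1$ with the following property. Let $I=[s,s+K^2\lambda^2]$, $B\ge1$ and $\kappa=B^2\lambda^{-3}$. Suppose $|u|\le\lambda/K$ on $I$. Then solutions of (2.1) satisfy
$$Z\lesssim\big(\lambda^{3/2}+U(I)/B\big)\|h(s)\|_2 . \tag{2.4}$$
If also $U(I)\le B\lambda^{3/2}$, then
$$\|h(s+|I|)\|_2\le\tfrac14\|h(s)\|_2+B\lambda^{-2}\|h(s)\|_1 . \tag{2.5}$$

*Proof.* The energy identity gives $H=\|h(s)\|_2$ and $|\!|\!|\nabla h|\!|\!|\le H$. So Lemma 2.1 gives (2.4), with a constant independent of $K$. If $U(I)\le B\lambda^{3/2}$, then (2.3) and the monotonicity of $\|h\|_2$ give
$$\|h(s+|I|)\|_2\le\frac{|\!|\!|h|\!|\!|}{K\lambda}\le\frac CKH+B\lambda^{-2}\|h(s)\|_1 .$$
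Fix $K\ge4C$. ∎

**Proposition 2.3.** Let $T_1>0$ and $A\ge0$. Suppose that on $[s,s+T]$ we have $K^4|u|^2\le T_1$, and that $U(I)\le A|I|^{1/2}$ for every subinterval with $|I|\ge T_1$. Then
$$\|P(s+T,s)\|_{1\to\infty}\lesssim T^{-1}e^{-cT/T_1}+T^{-2}+A^2T^{-5/2}.$$

*Proof.* On such a subinterval, apply (2.5) with $\lambda=|I|^{1/2}/K$ and $B=1+A|I|^{1/2}\lambda^{-3/2}$. Then $B\lambda^{-2}\lesssim|I|^{-1}+A|I|^{-5/4}$.

Let $n=\lfloor T/(8T_1)\rfloor$. Going backwards from $s+T/2$, lay out $n$ adjacent intervals of lengths $T_1+2^{-j}T/16$, for $0\le j<n$. Their total length is at most $T/4$. Use (2.2) before these intervals and (2.5) on each of them. This gives
$$\|P(s+T/2,s)\|_{1\to2}\lesssim4^{-n}T^{-1/2}+\sum_{j\ge0}4^{-j}2^{5j/4}\big(T^{-1}+AT^{-5/4}\big).$$
The adjoint equation gives the same bound for $\|P(s+T,s+T/2)\|_{2\to\infty}$. Multiply the two bounds. ∎

## 3. Proof of Theorem A

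Now $u$ is the velocity of $\omega$, so $\omega(t)=P(t,s)\omega(s)$. We use
$$\|u\|_\infty^2\lesssim\|\omega\|_1\|\omega\|_\infty,\qquad\|u\|_{L^\infty_yL^2_x}\lesssim\|\omega\|_{L^1_yL^2_x}. \tag{3.1}$$
The first bound is classical. The second holds because, after a Fourier transform in $x$, each component of the Biot–Savart kernel has modulus $\frac12e^{-|k||y-\bar y|}$. By (2.2) and (3.1), $\|u(t)\|_\infty\lesssim Rt^{-1/2}$.

**Lemma 3.1.** There is an absolute $\delta>0$ with the following property. In the setting of Lemma 2.2, if $\|\omega(s)\|_2\le\delta B$ and $R\le\delta\lambda^2/4$, then
$$U(I)\le B\lambda^{3/2},\qquad\|\omega(s+|I|)\|_2\le\delta B/2 .$$

*Proof.* We have
$$\|u_2\|_{L^\infty_yL^2_x}\le\Big\|\int\frac{|k|}{k^2+\eta^2}|\hat\omega|\,d\eta\Big\|_{L^2_k},\qquad\int\frac{|k|}{k^2+\eta^2}\,d\eta=\pi .$$
Splitting at $|k|=1$ bounds this norm by $C(\|\omega\|_1+\|\omega\|_2)$, so $U(I)$ is finite. Now split the frequencies into three regions.

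- The region $|\eta|>1/\lambda$ contributes at most $C\lambda^{3/2}|\!|\!|\partial_y\omega|\!|\!|$ to $U(I)$. This follows from Cauchy–Schwarz and $|k|/(k^2+\eta^2)\le1/|\eta|$.
- The region $|\eta|\le1/\lambda$, $|k|>\kappa$ contributes at most $\pi Z$, by Minkowski.
- The remaining region contributes at most $C|I|^{1/2}\kappa^{1/2}R=CKRB\lambda^{-1/2}$.

By (2.4) and the hypotheses,
$$U(I)\le C\delta\big(B\lambda^{3/2}+U(I)\big).$$
Choosing $C\delta\le1/2$ gives the first claim. The second then follows from (2.5). ∎

**Proof of (a).** Let $T_1=C_1R$, with $C_1$ a large absolute constant. On every interval $I\subset[R,\infty)$ with $|I|\ge T_1$, the number $\lambda=|I|^{1/2}/K$ satisfies $|u|\le\lambda/K$ and $R\le\delta\lambda^2/4$.

The function $B(t)=\max(1,\|\omega(t)\|_2/\delta)$ is nonincreasing. For $t\ge R$, Lemma 3.1 gives $B(t+T_1)\le\max(1,B(t)/2)$. Since $\|\omega(R)\|_2^2\le R$ by (2.2), we obtain, for $t\ge R$ and all such $I$,
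$$B(t)^2\le\max(1,CRe^{-ct/R}),\qquad U(I)\le B(\inf I)\,\lambda^{3/2}. \tag{3.2}$$
For $t\ge2R$, apply Proposition 2.3 on $[t/2,t]$ with $A=B(t/2)\,t^{1/4}$. The result is
$$\|P(t,t/2)\|_{1\to\infty}\lesssim t^{-2}+t^{-1}e^{-ct/R}. \tag{3.3}$$
For $t\le2R$, this bound follows from (2.2).

Finally, choose $C_0$ so that $T_0\ge\max(8,2R,T_1)$, and so that $B(t)=1$ and $te^{-ct/R}\le1$ for $t\ge T_0$. This proves (a).

**Proof of (b).** We first prove the interaction estimate
$$\int_s^\infty\|u\omega\|_1\,dt\lesssim R^2s^{-1/2}\log s\qquad(s\ge T_0). \tag{3.4}$$
Fix $t\ge T_0$ and $I=[t,2t]$. Let $\mu(r)=P(r,t/2)|\omega(t/2)|$, so that $\mu\ge|\omega|$. By (3.3), $\|\mu\|_2\lesssim R/t$ on $I$.

The Fourier transform of $\varrho=\int\mu\,dy$ is a multiple of $\hat\mu(r,k,0)$. So (2.4) and (3.2), with $B=1$ and $\lambda=\sqrt t/K$, give
$$\int_I\|\varrho\|_2^2\,dr\lesssim t\kappa R^2+Z^2\lesssim R^2t^{-1/2}.$$
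For any $t\ge2$ we have the pointwise bound
$$\frac1{|z|}\le\frac{\mathbf 1_{|z|\le1}}{|z|}+\frac{2\cdot\mathbf 1_{|x|\le t^2}}{1+|x|}+\frac1{t^2}. \tag{3.5}$$
Young's inequality therefore gives
$$\|u\omega\|_1\le\iint\frac{\mu(z)\mu(\bar z)}{|z-\bar z|}\lesssim\|\mu\|_2^2+\|\varrho\|_2^2\log t+R^2t^{-2}.$$
Integrating over $I$ and summing dyadically proves (3.4).

Next, the formula for $G$ gives $\|\partial_xG(t)\|_1\lesssim t^{-1/2}(1+t)^{-1}$ and $\|\partial_yG(t)\|_1\lesssim t^{-1/2}$. Hence
$$\|S(t)\nabla\cdot F\|_1\lesssim t^{-1/2}\|F\|_1, \tag{3.6}$$
$$\Big\|S(t)h-G(t)\int h\Big\|_1\lesssim\int\min\big(1,\,|x|t^{-3/2}+|y|t^{-1/2}\big)|h| . \tag{3.7}$$
Also $|\nabla G(r,z)|\lesssim r^{-1/2}G(r,z/\sqrt2)$, and the $x$-marginal of $G(r)$ is $O(r^{-3/2})$. With (3.5), this gives, for $r\ge2$,
$$\sup_{\bar z}\int\frac{|\nabla G(r,z)|}{|z-\bar z|}\,dz\lesssim r^{-2}\log r. \tag{3.8}$$

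Let $\omega^{\rm lin}(r)=S(r-s)\omega(s)$ and $d=\omega-\omega^{\rm lin}$. By (3.6),
$$\|d(t')\|_1\lesssim\int_s^{t'}(t'-r)^{-1/2}\|u\omega\|_1\,dr .$$
Averaging in $t'$ and using (3.4), we find $t'\in[3t/4,t]$ with $\|d(t')\|_1\lesssim R^2(st)^{-1/2}\log s$.

On $[t',t]$, the function $d$ solves (2.1) with source $-u\cdot\nabla\omega^{\rm lin}$. There $r-s\ge t/4$, so (3.8) bounds the $L^1$ norm of the source by $CR^2t^{-2}\log t$. Thus
$$\|d(t)\|_1\le\|d(t')\|_1+CR^2t^{-1}\log t .$$
Since $t^{-1/2}\log t$ decreases for $t\ge8$, this proves (b).

**Proof of (c).** Fix $s\ge T_0$. Apply (3.7) to $h=\omega(s)-\Gamma G(s)$, which has mean zero, and add (b). This proves the case $p=1$. It also gives the rate, on taking $s$ late enough that the first moment is finite.

The difference $\omega-\Gamma G$ solves (2.1) with source $-\Gamma u\cdot\nabla G$. By (a) and (3.1), this source is $O(R^2t^{-7/2})$ in $L^\infty$ for large $t$. So (3.3) gives
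$$t^2\|\omega(t)-\Gamma G(t)\|_\infty\lesssim\|\omega(t/2)-\Gamma G(t/2)\|_1+R^2t^{-1/2}.$$
Interpolation completes the proof. ∎

## 4. The free energy of a co-rotating vortex

### 4.1 Vortex units and the energy law

Put $\varepsilon=1/\theta$, $\Lambda=\log\theta$, and
$$f(\tau,z)=-\frac1{4\pi}\,\omega(\theta\tau,\sqrt\theta z).$$
The time $t_*$ corresponds to $\tau=\Lambda$. The function $f$ is a probability density with $\int yf=0$, and
$$\partial_\tau f+\varepsilon^{-1}\big(y\partial_xf+v\cdot\nabla f\big)=\Delta f,\qquad v=(\partial_y\phi,-\partial_x\phi),\quad\phi=2\log|\cdot|*f. \tag{4.1}$$
A dot denotes $d/d\tau$, and a bar denotes evaluation at $\bar z$. Define
$$M=\|f\|_\infty,\qquad Y=\int y^2f,\qquad W=\iint\log|z-\bar z|\,f\bar f,$$
$$E=\frac Y2+W,\qquad\mathcal S(f)=-\int f\log f .$$
By (2.2), (3.1) and Theorem A(a),
$$\|f\|_2^2\le\frac1{8\pi\tau},\qquad M\le\frac1{4\pi\tau},\qquad\|v\|_\infty^2\lesssim M\lesssim\frac{e^{-c\tau}}\tau+\frac\varepsilon{\tau^2}. \tag{4.2}$$

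The first variation of $E$ is $y^2/2+\phi$. This is the stream function of the total flow, so transport conserves $E$. Therefore
$$\dot E=\int f\,\Delta(y^2/2+\phi)=1+4\pi\|f\|_2^2,\qquad\dot{\mathcal S}=\int\frac{|\nabla f|^2}f . \tag{4.3}$$

Let $\tau_0=\varepsilon t_0$ and $r=r_0/\sqrt\theta\le1$. By (1.2) and Jensen's inequality, $E(\tau_0)\le\log r+C$. For $\tau\ge\tau_0$ we have $4\pi\|f\|_2^2\le\min(4\pi Dr^{-2},1/(2\tau))$. The integral of this bound over $[0,1]$ is at most $C-\log r$. Hence $E(1)\le C$. This cancellation is where the sharp constant in (2.2) is needed.

Conversely, splitting at $|z-\bar z|=M^{-1/2}$ gives $W\ge-\frac12\log M-C$. Also $\int_1^\infty M\,d\tau\le C$ by (4.2). Since $E$ is increasing, we conclude that
$$|E(\tau)-\tau|\le C\quad(\tau\ge1),\qquad Y(\tau)\le C+\log(1/\tau)\quad(\tau_0<\tau\le1). \tag{4.4}$$

### 4.2 Coercivity

We use the one-dimensional logarithmic Hardy–Littlewood–Sobolev inequality [CL1, Be]. It states that a probability density $\rho$ on $\mathbb R$ with finite entropy and finite logarithmic moment satisfies
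$$W_1(\rho):=\iint\log|x-\bar x|\,\rho\bar\rho\ \ge\ \mathcal S(\rho)-\log2\pi. \tag{4.5}$$

**Lemma 4.1.** There is an absolute constant $C_*$ with the following property. Let $f$ be a bounded probability density on $\mathbb R^2$ with finite second moment. Let $x_0$ be a median of $\rho=\int f\,dy$, and set $\mathcal F=E-\mathcal S(f)+C_*$. Then
$$\mathcal F\ge1+Y/4,\qquad\int\log_+\big(e^{-E}|x-x_0|\big)f\le C\mathcal F .$$

*Proof.* Clearly $W\ge W_1(\rho)$. Subadditivity of entropy and comparison with a Gaussian give $\mathcal S(f)\le\mathcal S(\rho)+Y/4+C$. In particular $\rho$ has finite entropy, so the logarithms below are integrable.

Write $\rho=\frac12(\rho_++\rho_-)$, where $\rho_\pm$ are probability densities on the two sides of $x_0$. Let $x_\pm$ be independent random variables with these laws. Put
$$\ell_\pm=\log|x_\pm-x_0|,\qquad\ell=\tfrac12(\mathbb E\ell_++\mathbb E\ell_-),\qquad d=\mathbb E|\ell_+-\ell_-| .$$
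Then $\mathbb E\log|x_+-x_-|\ge\mathbb E\max(\ell_+,\ell_-)=\ell+d/2$. By Jensen's inequality, $\mathbb E|\ell_\pm-\mathbb E\ell_\mp|\le d$, so
$$\Theta:=\int\big|\log|x-x_0|-\ell\big|\,\rho\le2d .$$
Apply (4.5) to $\rho_\pm$, and use $\mathcal S(\rho_+)+\mathcal S(\rho_-)=2\mathcal S(\rho)-2\log2$. This gives
$$W_1(\rho)=\tfrac14W_1(\rho_+)+\tfrac14W_1(\rho_-)+\tfrac12\mathbb E\log|x_+-x_-|\ \ge\ \tfrac12\mathcal S(\rho)+\tfrac12\ell+\tfrac18\Theta-C. \tag{4.6}$$
Gibbs' inequality with the probability density $(32|x-x_0|)^{-1}e^{-|\log|x-x_0|-\ell|/8}$ gives $\mathcal S(\rho)\le\ell+\Theta/8+C$. Hence $W_1(\rho)-\mathcal S(\rho)\ge\Theta/16-C$. For a suitable $C_*$, it follows that
$$\mathcal F\ge1+Y/4+\Theta/16 .$$
Inequality (4.6) also gives $\ell\le2W-\mathcal S(\rho)+C\le E+\mathcal F+C$. The integral in the statement is at most $\Theta+(\ell-E)_+$, which is therefore at most $C\mathcal F$. ∎

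For our solution and $\tau\ge1$, it follows that
$$Y+\int\log_+\big(e^{-\tau}|x-x_0(\tau)|\big)f+\int f\log_+(e^\tau f)\le C\mathcal F. \tag{4.7}$$
The first two terms are bounded by Lemma 4.1 and (4.4). For the third, let $F(x,y)=e^\tau f(x_0+e^\tau x,y)$. Then $\int F\log F=\tau-\mathcal S(f)\le\mathcal F+C$. The negative part of $F\log F$ is at most $Fq+e^{-q}$, with $q=y^2+2\log(1+|x|)$. Its integral is controlled by the first two terms.

### 4.3 A localized virial

Let $\chi(X)=X/(1+|X|)$ and $g(X)=1/(1+|X|)$. Then $\chi'=g^2$ and $|\chi''|\le2$. Set $X=\varepsilon(x-\xi(\tau))$, where the centre $\xi$ is defined by
$$\int\chi(X)f=0 .$$
This determines $\xi$ uniquely, and $\xi$ is $C^1$ by the implicit function theorem. Define
$$w=\varepsilon\dot\xi,\qquad V=\int\chi(X)\,yf,\qquad J=\int\frac{|\partial_yf+g(X)(y-w)f|^2}f,\qquad N=\Lambda-\tau .$$

**Proposition 4.2.** For all $\tau\ge1$,
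$$\mathcal F(\tau)\le C+(\tau-\Lambda)_+ . \tag{4.8}$$
Moreover, there is a constant $N_0\ge1$ such that, if $\Lambda-N_0\ge1$, then on $[1,\Lambda-N_0]$
$$\int_1^{\Lambda-N_0}J\,d\tau\le C,\qquad\int(1-g)f\le\frac CN,\qquad|w|\le C\big(N^{-1/2}+e^{-c\tau}\big). \tag{4.9}$$

*Proof.* **Step 1: a differential inequality.** Differentiating the constraint on $\xi$ gives
$$\int\big[g^2(y-w+v_1)+\varepsilon^2\chi''\big]f=0. \tag{4.10}$$
Differentiate $V$ and subtract $w$ times (4.10). This gives
$$\dot V=\int g^2(y-w)^2f+\int(g^2v_1+\varepsilon^2\chi'')(y-w)f+\varepsilon^{-1}\int\chi v_2f .$$
Let $\mathcal K=(\chi(X)-\chi(\bar X))/(X-\bar X)\ge0$. Symmetrizing the Biot–Savart law,
$$\varepsilon^{-1}\int\chi v_2f=-\iint\mathcal K\,\frac{(x-\bar x)^2}{|z-\bar z|^2}\,f\bar f\ge-\iint\mathcal Kf\bar f .$$
Expanding $J$ and integrating by parts in $y$,
$$\int\frac{|\partial_yf|^2}f=J+2\int gf-\int g^2(y-w)^2f .$$
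Combining these three relations with (4.3), we obtain
$$\dot{\mathcal F}-\dot V+J\le\mathcal Q+4\pi M+(\|v\|_\infty+2\varepsilon^2)(\sqrt Y+|w|), \tag{4.11}$$
where
$$\mathcal Q=1-2\int gf+\iint\mathcal Kf\bar f=\Big(\int(1-g)f\Big)^2+\iint(\mathcal K-g\bar g)f\bar f .$$

The function $\chi$ is a Möbius map on each half-line, so $\mathcal K=g\bar g$ when $X\bar X\ge0$. When $X\bar X<0$, a direct computation gives
$$\mathcal K-g\bar g=\frac{2|X||\bar X|}{|X|+|\bar X|}\,g\bar g\le2\min(|X|,|\bar X|,1). \tag{4.12}$$

**Step 2: $\mathcal Q$ is quadratic in the escaped mass.** Consider a time $\tau\ge1$ at which $\mathcal F\le c_0N$, where $c_0\le1$ is a small constant. Call the set $\{\varepsilon|x-x_0|\le e^{-N/2}\}$ the core. Let $m$ be the mass outside the core, and put $\alpha=m+e^{-N/2}$.

Outside the core we have $e^{-\tau}|x-x_0|\ge e^{N/2}$. So (4.7) gives $\alpha\le C\mathcal F/N$. Fix $c_0$ so that this implies $\alpha\le1/24$.

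Let $X_0=\varepsilon(x_0-\xi)$. The constraint on $\xi$ gives $|\chi(X_0)|\le e^{-N/2}+2m\le2\alpha$. Hence $|X_0|\le4\alpha$, and $|X|\le5\alpha$ on the core. Consequently
$$\int(1-g)f\le6\alpha,\qquad\int(1-g^2)f\le12\alpha\le\tfrac12 .$$

To integrate (4.12), consider the pairs with $X\bar X<0$.

- If both points lie in the core, then $|X|+|\bar X|=|X-\bar X|\le2e^{-N/2}$.
- Pairs with exactly one point in the core have mass at most $2m$, and for them the minimum is at most $5\alpha$.
- The remaining pairs have mass at most $m^2$.

Therefore $\mathcal Q\lesssim\alpha^2+e^{-N/2}\lesssim\mathcal F^2/N^2$.

Next, (4.10), the identity $\int yf=0$ and Cauchy–Schwarz give
$$|w|\le2\big(\sqrt{12\alpha Y}+\|v\|_\infty+2\varepsilon^2\big).$$
Since $\varepsilon\le e^{-\tau}$ here, (4.2) and (4.11) now yield
$$\dot{\mathcal F}-\dot V+J\le C\mathcal F^2N^{-2}+Ce^{-c\tau}\sqrt{\mathcal F}. \tag{4.13}$$

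**Step 3: continuation.** We have $|V|\le\sqrt Y\le2\sqrt{\mathcal F}$. Also $\mathcal F(1)\le C$, because $\mathcal S\ge-\log M$. Take a large constant $\Phi>\mathcal F(1)$ and set $N_0=\max(\Phi^2,\Phi/c_0)$.

Suppose that $\mathcal F\le\Phi$ on $[1,\tau]$, with $\tau\le\Lambda-N_0$. Then (4.13) holds on this interval, and integrating it gives
$$\mathcal F(\tau)+\int_1^\tau J\le C\big(1+\sqrt\Phi+\Phi^2/N_0\big)\le\Phi/2,$$
provided $\Phi$ is large in terms of $D$. By continuity this bound holds up to $\Lambda-N_0$. Together with Step 2, it proves (4.9).

Finally, $\mathcal S$ is nondecreasing and $E=\tau+O(1)$. So $\mathcal F(\tau)\le\mathcal F(\tau')+\tau-\tau'+C$ whenever $\tau\ge\tau'\ge1$. Taking $\tau'=\max(1,\Lambda-N_0)$ gives (4.8) at the remaining times. ∎

## 5. Proof of Theorem B(a) and B(c)

By (4.7) and (4.8),
$$Y(\tau)\lesssim1+(\tau-\Lambda)_+\qquad(\tau\ge1). \tag{5.1}$$
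This is the variance bound in (a).

For $1\le\tau\le\Lambda$, the same estimates place $9/10$ of the mass in a rectangle $\{|x-x_0|\le Ce^\tau,\ |y|\le C\}$. Hence $M(\tau)\gtrsim e^{-\tau}$.

**Two inequalities.** For $h\ge0$,
$$\|h\|_{L^1_yL^2_x}^2\lesssim\|h\|_\infty\Big(\int h\Big)^{1/2}\Big(\int y^2h\Big)^{1/2}. \tag{5.2}$$
To see this, let $n(y)=\int h\,dx$. The left side is at most $\|h\|_\infty(\int\sqrt n)^2$, and $(\int\sqrt n)^2\le\frac\pi a\int(a^2+y^2)n$ for every $a>0$. Optimizing in $a$ gives (5.2).

Next, apply Proposition 2.3 to $\omega$ on $[\theta\tau,\theta(\tau+\sigma)]$. By (3.1), we may take $T_1=C\theta M(\tau)$ and $A=C\theta^{3/4}\sup\|f\|_{L^1_yL^2_x}$. Since $e^{-c\sigma/M}\lesssim M^2/\sigma^2$, we obtain, for $\sigma\ge1$,
$$M(\tau+\sigma)\lesssim\sigma^{-2}\big(M(\tau)^2+\varepsilon\big)+\sigma^{-5/2}\sup_{[\tau,\tau+\sigma]}\|f\|_{L^1_yL^2_x}^2 . \tag{5.3}$$

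**The upper bound before $\Lambda$.** Let $1\le\tau\le\Lambda$, $\tau'\in[\tau,\tau+1]$ and $b\ge e$. By (4.7) and (4.8), the set $\{f(\tau')>be^{-\tau'}\}$ carries mass at most $C/\log b$. Apply (5.2) separately on this set and on its complement. This gives
$$\|f(\tau')\|_{L^1_yL^2_x}^2\lesssim M(\tau)(\log b)^{-1/2}+be^{-\tau}.$$
Then (5.3) with $\sigma=1$ gives
$$M(\tau+1)\le C\big(M(\tau)+(\log b)^{-1/2}\big)M(\tau)+Cbe^{-\tau}.$$
Recall that $M\le1/(4\pi\tau)$. So we can choose constants $b$ and $\tau_1$ such that
$$M(\tau+1)\le\tfrac1{10}M(\tau)+Ce^{-\tau}\qquad(\tau_1\le\tau\le\Lambda).$$
Since $e/10<1$, iteration gives $M\lesssim e^{-\tau}$ on $[1,\Lambda]$. As $\|\omega\|_\infty=4\pi M$, this proves (a).

**The amplitude after $\Lambda$.** We now know that $M\lesssim\varepsilon$ for $\tau\ge\Lambda$. Insert (5.1) and (5.2) into (5.3), with $\tau=\Lambda$. This gives
$$M(\Lambda+\sigma)\lesssim\varepsilon(1+\sigma)^{-2}\qquad(\sigma\ge0). \tag{5.4}$$

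For the reverse inequality, fix $\sigma\ge0$ and put $b=b_0(1+\sigma)^{3/2}$, with $b_0\ge1$. Test (4.1) against
$$\varphi=\frac{q^2}{1+q^2},\qquad q=\frac{\varepsilon(x-x_0(\Lambda))}b .$$
At time $\Lambda$ we have $\int\varphi f\le\frac1{10}+Cb_0^{-2}$. Afterwards $\frac d{d\tau}\int\varphi f\lesssim b^{-1}(1+\sqrt Y)$, so the increase up to time $\Lambda+\sigma$ is at most $C/b_0$.

For large $b_0$ we get $\int\varphi f(\Lambda+\sigma)\le1/8$. So at least $3/4$ of the mass lies in $\{|q|\le1\}$. By (5.1), half of the mass then lies in a rectangle of area $C\varepsilon^{-1}(1+\sigma)^2$. Thus (5.4) is two-sided, which is the first claim of (c).

**Relaxation.** Return to the original variables. By (3.1), (5.1), (5.2) and (5.4), for $r\ge0$,
$$\|u\omega(t_*+r)\|_1\lesssim\|\omega(t_*+r)\|_{L^1_yL^2_x}^2\lesssim\theta^2(\theta+r)^{-3/2}.$$
With $T=t-t_*$, Duhamel's formula and (3.6) give
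$$\|\omega(t)-S(T)\omega(t_*)\|_1\lesssim\theta^2\int_0^T(T-r)^{-1/2}(\theta+r)^{-3/2}dr\lesssim R\sqrt{\theta/T}.$$

It remains to bound the first moments at time $t_*$. In vortex units,
$$\frac d{d\tau}\int\sqrt{1+x^2}\,f\le\varepsilon^{-1}\big(\sqrt Y+\|v\|_\infty\big)+1 .$$
Integrate from $\tau_0$ to $\Lambda$, using (1.2), (4.2), (4.4) and (5.1). This gives $\int|x|f(\Lambda)\lesssim\Lambda/\varepsilon$. In the original variables, therefore,
$$\int|x||\omega(t_*)|\lesssim R\sqrt\theta\,t_*,\qquad\int|y||\omega(t_*)|\lesssim R\sqrt\theta .$$
Now (3.7) gives $\|S(T)\omega(t_*)+RG(T)\|_1\lesssim R\sqrt\theta\,(t_*+T)\,T^{-3/2}$. This proves (c). ∎

## 6. Proof of Theorem B(b)

We may assume $\Lambda>N_0+2$, since otherwise the whole interval can be taken as the exceptional set. For $2\le\tau\le\Lambda-N_0$, let $J_{\rm av}(\tau)$ be the mean of $J$ over $[\tau-e^{-N},\tau]$. The length $e^{-N}$ is the turnover time of the vortex, and it varies by a factor of at most $e$ across this interval. So Fubini's theorem and (4.9) give $\int J_{\rm av}\,d\tau\le C$.

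By Chebyshev's inequality, it suffices to find $n=n(\beta,D)$ such that the conclusion of (b) holds whenever
$$n\le\tau\le\Lambda-n\qquad\text{and}\qquad J_{\rm av}(\tau)\le1/n .$$
We argue by compactness. Take any sequence of vortices with constant $D$, and times $\tau_n$, such that $\tau_n\to\infty$, $N_n\to\infty$ and $J_{\rm av}(\tau_n)\to0$. Put $L_n=e^{\tau_n}$, $\nu_n=e^{-N_n}$, and
$$F_n(s,x,y)=L_n\,f_n\big(\tau_n+\nu_ns,\ x_0(\tau_n)+L_nx,\ y\big),\qquad-1\le s\le0 .$$
We must show that a subsequence of $F_n(0)$ converges in $L^1$ to
$$\frac{l}{\pi(l^2+(x-a)^2)}\cdot\frac{e^{-y^2/2}}{\sqrt{2\pi}},\qquad\text{with }C^{-1}\le l\le C. \tag{6.1}$$

**Step 1: weak compactness.** The rescaled equation is
$$\partial_sF_n+y\partial_xF_n+\nabla\cdot(b^nF_n)=\nu_n(L_n^{-2}\partial_x^2+\partial_y^2)F_n, \tag{6.2}$$
where $b^n=(v_1,L_nv_2)$ is divergence free. By (4.2), $\|b^n_1\|_\infty\to0$. The second component is
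$$b^n_2(z)=-2\int\frac{x-\bar x}{(x-\bar x)^2+L_n^{-2}(y-\bar y)^2}\,\bar F_n\,d\bar z .$$
By part (a), (3.1) and (5.2), uniformly in $s$,
$$\|F_n\|_\infty+\int y^2F_n+\|b^n_2\|_{L^\infty_yL^2_x}+\|b^n_2F_n\|_1\le C .$$
By (4.7), also $\int\log_+|x|\,F_n(0)\le C$. For test functions $\varphi$, (6.2) gives
$$\Big|\frac d{ds}\int\varphi F_n\Big|\lesssim\|\nabla\varphi\|_\infty+\|\nabla^2\varphi\|_\infty .$$
So the family $F_n(s)$ is uniformly tight and weakly equicontinuous in $s$. Along a subsequence, for every $s$, it converges narrowly and weakly in $L^2$ to a probability density $F(s)\le C$.

**Step 2: the Gaussian factor.** Let $g_n,w_n$ denote $g(X),w$ in the new variables. By (4.9), $w_n\to0$ and $\int(1-g_n)F_n\to0$, uniformly in $s$. The function $g_n$ is $\nu_n$-Lipschitz in $x$, so tightness gives $g_n\to1$ locally uniformly.

Put $e_n=\partial_yF_n+g_n(y-w_n)F_n$. Then
$$\int_{-1}^0\!\int\frac{e_n^2}{F_n}=J_{\rm av}(\tau_n)\to0 .$$
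Hence $(1+|y|)e_n\to0$ in $L^1$, and $\partial_yF_n$ is bounded in $L^2$, both on $[-1,0]\times\mathbb R^2$. In the limit $\partial_yF+yF=0$, so
$$F=\rho(s,x)\,\frac{e^{-y^2/2}}{\sqrt{2\pi}} .$$
Testing (6.2) against $\varphi(x)\in C_c^\infty(\mathbb R)$ shows that $\rho$ does not depend on $s$. Testing $e_n$ against $y\varphi'(x)$ gives
$$\int_{-1}^0\!\int\varphi'\,y^2F_n\to\int\varphi'\rho. \tag{6.3}$$

**Step 3: the Cauchy factor.** Test (6.2) against $y\varphi(x)$ and integrate over $[-1,0]$. The boundary terms tend to zero, because $F$ is even in $y$ and the second moments in $y$ are bounded. The terms containing $b_1^n$ or $\nu_n$ also tend to zero. The force term is
$$\int\varphi\,b_2^nF_n=-\iint\frac{\varphi(x)-\varphi(\bar x)}{x-\bar x}\cdot\frac{(x-\bar x)^2}{(x-\bar x)^2+L_n^{-2}(y-\bar y)^2}\,F_n\bar F_n .$$
The second fraction lies in $[0,1]$. It tends to $1$ in $F_n\otimes F_n$-probability, because the $F_n$ are bounded and tight. With (6.3), we obtain
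$$\int\varphi'\rho=\iint\frac{\varphi(x)-\varphi(\bar x)}{x-\bar x}\,\rho\bar\rho .$$

By approximation in the Lipschitz seminorm, we may take $\varphi=(x-\zeta)^{-1}$ with $\operatorname{Im}\zeta>0$. As in the theory of log-gases, this gives a Riccati equation for the Stieltjes transform $\mathcal G(\zeta)=\int\rho(x)(x-\zeta)^{-1}dx$:
$$\mathcal G'=\mathcal G^2 .$$
Since $\mathcal G$ is holomorphic with positive imaginary part, $\mathcal G(\zeta)=(a-il-\zeta)^{-1}$ for some $a\in\mathbb R$ and $l\ge0$. The bound $\operatorname{Im}\mathcal G\le\pi\|\rho\|_\infty\le C$ forces $l\ge1/C$. Stieltjes inversion then shows that $\rho$ is the Cauchy density in (6.1). Finally, $\int\log_+|x|\,\rho\le C$ forces $l\le C$.

**Step 4: strong convergence.** Apply Lemma 2.1 and (2.3) to (6.2) on $I=[-1,0]$. The bounds from Steps 1 and 2 give
$$\limsup_n|\!|\!|(1-\Pi)F_n|\!|\!|\lesssim\lambda+\kappa^{-1/2}\big(\lambda^{-1/2}+\lambda^{-2}\big).$$
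The right side is arbitrarily small if we first take $\lambda$ small and then $\kappa$ large. For fixed $\lambda$ and $\kappa$, we have $\Pi F_n\to\Pi F$ in $L^2$, because the Fourier transforms converge pointwise and boundedly. Thus $F_n\to F$ in $L^2(I\times\mathbb R^2)$.

Since $\|F_n(s)\|_2$ is nonincreasing in $s$,
$$\limsup_n\|F_n(0)\|_2\le\lim_n|\!|\!|F_n|\!|\!|=\|F\|_2 .$$
Together with weak convergence, this gives $F_n(0)\to F$ in $L^2$. By tightness, the convergence holds in $L^1$. This proves (6.1) and completes the proof of Theorem B. ∎
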